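# Bowen's formula without separation: dimension and area of Julia sets of expanding rational semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff dimension of the Julia set of every expanding rational semigroup, or irreducible rational graph-directed Markov system, that has a generator of degree at least two and is not monomial. No separation, transversality or Diophantine condition is assumed. In particular, the exact overlaps conjecture holds for these systems. In the supercritical case we prove that the Julia set has positive area, or positive length if it lies in a circle. The proof also shows that, for an open and dense set of analytic iterated function systems on an interval, every supercritical self-conformal measure is absolutely continuous.

## 1. Introduction

A *rational graph-directed Markov system* $S$ is a finite directed graph with a nonempty finite set of nonconstant rational maps, the generators, on each edge. A *word* is a path together with a generator on each of its edges. It defines a rational map by composition. Let $H_i^j$ be the set of maps defined by words from vertex $i$ to vertex $j$. Let $J_i$ be the non-normality locus of $\bigcup_jH_i^j$, and put $J(S)=\bigcup_iJ_i$. A system with one vertex is a finitely generated rational semigroup.

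We assume that $S$ is irreducible, and expanding in the sense of [AJSW]. Thus, in the spherical metric,
$$\|g'(y)\|\ge ce^{cn}\tag{1.1}$$
whenever $g$ is defined by a word of length $n$ ending at $j$ and $g(y)\in J_j$. Let $\delta(S)$ be the zero of the pressure function. Let $s(S)$ be the exponent of convergence of
$$\sum_{g\in H_i^j}\ \sum_{g(y)=x}\|g'(y)\|^{-t},\qquad x\in J_j .$$
Each map is counted once, however many words define it. We say that $S$ has an *exact overlap* if two different words with the same endpoints define the same map.

### Previous results

Sumi [Su] proved $\dim_HJ\le s\le\delta$ for expanding semigroups, with equality under the open set condition. Arimitsu, Jaerisch, Sumi and Watanabe [AJSW] proved $\dim_HJ(S)=\delta(S)$ under the backward separating condition. For overlapping semigroups, Sumi and Urbański [SU] proved $\dim_HJ=\min\{2,\delta\}$, and positive area when $\delta>2$, for *almost every* member of a family satisfying a transversality condition.

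For iterated function systems (IFSs), Hochman's theorem [Ho] was extended to analytic systems by Rapaport [Ra] and to holomorphic systems by Feng and Rapaport [FR]. These theorems assume exponential separation and concern dimension only. Sufficient conditions for exponential separation are given in [BKT, Kä]. The exact overlaps conjecture was recently proved for self-similar measures on the line; see [EO].

### New results

Call $S$ *monomial* if Möbius coordinates can be chosen at the vertices so that every generator has the form $az^k$, $k\in\mathbb Z$. Put $d(S)=1$ if $J_i$ lies in a circle, and $d(S)=2$ otherwise. We check in §3 that $s(S)$ and $d(S)$ do not depend on the choices made.

**Theorem A.** *Let $S$ be irreducible, expanding and not monomial, with a generator of degree at least two. Then*
$$\dim_HJ(S)=\dim_BJ(S)=\min\{d(S),s(S)\}.$$
*If $s(S)>d(S)$, then $J(S)$ has positive $d(S)$-dimensional Hausdorff measure. The same statements hold for each $J_i$.*

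**Corollary B.** *Suppose also that $S$ is aperiodic. If $S$ has no exact overlap, then $s(S)=\delta(S)$, and otherwise $s(S)<\delta(S)$. Hence Bowen's formula $\dim_HJ(S)=\delta(S)$ holds if and only if $S$ has no exact overlap and $\delta(S)\le d(S)$.*

For example, **for any three distinct numbers $c_1,c_2,c_3$ of modulus less than $1/4$, the Julia set of $\langle z^2+c_1,z^2+c_2,z^2+c_3\rangle$ has positive area** (§5).

Monomial systems must be excluded. If $\vartheta/\pi$ is irrational, then $\langle z^4,e^{i\vartheta}z^4,2z^4\rangle$ has $s=\log12/\log4$, while its Julia set is a Cantor set of circles of dimension $3/2$. Via $\log|z|$, monomial systems reduce to self-similar systems on the line. We do not treat systems consisting only of Möbius maps.

The analytic half of the proof is a theorem on IFSs. Let $\Omega\subset\mathbb C$ be bounded, open and convex. Let $\Phi=\{\varphi_i\}_{i\in I}$ be a finite family of maps, univalent near $\overline\Omega$, with $\varphi_i(\overline\Omega)\subset\Omega$ and $\sup_\Omega|\varphi_i'|<1$. We consider two cases:

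- $\mathbb K=\mathbb C$ and $d=2$;
- $\mathbb K=\mathbb R$ and $d=1$, where each $\varphi_i$ preserves $\Omega\cap\mathbb R\neq\emptyset$.

Let $K\subset\mathbb K$ be the attractor. Write $\varphi_u=\varphi_{u_1}\circ\dots\circ\varphi_{u_n}$ and $\mathcal N\varphi=\varphi''/\varphi'$. Our hypotheses are:

**(D)** There is $c>0$ such that $\sup_\Omega|\mathcal N\varphi_u-\mathcal N\varphi_v|\ge c$ whenever $u,v$ have equal length and different last letters.

**(N)** If $d=1$, then $K$ is not a point. If $d=2$, then no univalent map on $\Omega$ sends $K$ into a line.

For a positive probability vector $p$, let $\mu=\sum p_i\varphi_i\mu$ be the self-conformal measure. Put $H=-\sum p_i\log p_i$ and $\chi=-\sum p_i\int\log|\varphi_i'|\,d\mu$.

**Theorem C.** *Under (D) and (N), $\dim\mu=\min\{d,H/\chi\}$. If $H/\chi>d$, then $\mu$ is absolutely continuous on $\mathbb K$.*

The dimension formula in Theorem C is essentially known [Ra, FR, BKT, Kä], and our argument reproves it at little extra cost. Absolute continuity is the new assertion. Condition (D) is the dual separation condition of [BKT, Kä]. It holds on a $C^2$-open and dense set of analytic IFSs on an interval [Kä], which gives the last statement of the abstract.

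### Method

In §2 we show that, at every small scale, $\mu$ is close to a mixture of convolutions whose two factors have a random relative scaling. Seeking convolution structure in excess entropy follows Hochman [Ho]. Using nonlinearity to randomize a scaling goes back to Moreira and to [HS]. Passing from full dimension to absolute continuity by a small Fourier gain follows Shmerkin [Sh]. See [AC] for recent work on absolute continuity of convolutions and projections.

In §4 we prove a rigidity theorem for rational maps, inspired by Levin's work on symmetries of Julia sets [Le]. In §5 we use it to find, inside any $S$ as in Theorem A, an IFS satisfying (D) and (N) with almost no loss of exponent.

Positive constants $c,C$ may change from line to line. We write $\Delta_r=\{|z|<r\}$.

## 2. Proof of Theorem C

Put $\rho_u=\sup_\Omega|\varphi_u'|$ and $\tau=\max_i\rho_i$, and fix $y_*\in K$. All $\varphi_u$ are univalent on a fixed convex neighbourhood $\Omega'$ of $\overline\Omega$. By Koebe's theorem, the maps $(\varphi_u-\varphi_u(y_*))/\rho_u$ lie in a compact family of univalent maps on $\Omega'$. In particular they are uniformly bi-Lipschitz on $\overline\Omega$, and $\rho_{uv}\asymp\rho_u\rho_v$.

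Let $W(r)$ be the set of words $u$ with $\rho_u\le r$ that have no proper prefix with this property. Then $\rho_u\asymp r$ on $W(r)$, and $\mu=\sum_{u\in W(r)}p_u\varphi_u\mu$. Random words are always chosen with the product weights $p_u$.

By [FH], $\mu$ is exact dimensional, of some dimension $\alpha\le\min\{d,H/\chi\}$. Hence its Shannon entropy on a grid of side $r$ satisfies
$$H(\mu;r)=(\alpha+o(1))\log(1/r).\tag{2.1}$$

### 2.1. Regularity

**Lemma 2.1.**

(a) *There is $\alpha_0>0$ with $cr^C\le\mu(B(y,r))\le Cr^{\alpha_0}$ for $y\in K$ and $0<r<1$.*

(b) *For every word $v$ and all $z,\xi\in\mathbb K$ with $|\xi|=1$,*
$$\varphi_v\mu\{y:|\operatorname{Re}(\xi(y-z))|\ge c\rho_v\}\ge c.$$

(c) *For each $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for small $r$, the union of all dyadic cubes of side $r'\le r$ and mass greater than $(r')^{\alpha-\varepsilon}$ has mass at most $r^{c_\varepsilon}$.*

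*Proof.* (a) The ball contains a cylinder of length $O(1+\log(1/r))$, which gives the lower bound. By (N), there are two disjoint cylinders of equal length. A small set misses one of them. So the supremum $m(r)$ of the masses of sets of diameter at most $r$ satisfies $m(r)\le(1-c)m(Cr)$ for small $r$. This gives the upper bound.

(b) By (N) and compactness, $\varphi_v(K)/\rho_v$ has width at least $c$ in every direction of $\mathbb K$. Now apply the lower bound in (a).

(c) We argue as in [SS]. For $q>1$, let $H_q$ denote Rényi entropy of order $q$, and let $H_q(n)$ be its value for $\mu$ on dyadic cubes of side $2^{-n}$. Take independent $u\in W(2^{-n})$ and $Y\sim\mu$. Let $Z_1$ be the level-$n$ cube containing $\varphi_u(y_*)$, and $Z_2$ the level-$(n+m)$ cube containing $\varphi_u(Y)$. Convexity of $x^q$ gives
$$H_q(Z_1,Z_2)\ge H_q(Z_1)+\min_uH_q(Z_2\mid u).$$
Variables that determine each other up to $C$ choices have Rényi entropies within $\log C$. Therefore $H_q(n+m)\ge H_q(n)+H_q(m)-C$, with $C$ independent of $q$.

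Choose $m$ large using (2.1), and then $q$ close to $1$. It follows that $H_q(n)\ge(\alpha-\varepsilon/2)n\log2$ for large $n$. By Markov's inequality, the heavy cubes of level $n$ have total mass at most $2^{-n(q-1)\varepsilon/2}$. Sum over $n$. ∎

### 2.2. Equidistribution of derivatives

The next lemma is proved by Dolgopyat's method [Do]; compare [ARW, BS].

**Lemma 2.2.** *There is $C_1$ such that, for $R\ge2$, $n\ge C_1\log R$, every word $u$, every $y\in K$ and every $t_0\in\mathbb K^\times$,*
$$p\{w\in I^n:|\varphi_{uw}'(y)/t_0-1|\le1/R\}\le CR^{-d}.$$

*Proof.* Let $e_\zeta(t)=\exp(i\operatorname{Re}(\zeta\log t))$, where $\zeta\in\mathbb R$ if $d=1$ and $\zeta\in\mathbb R+i\mathbb Z$ if $d=2$. For $C^1$ functions on $\overline\Omega\cap\mathbb K$, put
$$\mathcal L_\zeta f=\sum_i p_i\,e_\zeta(\varphi_i')\,f\circ\varphi_i .$$
Assume $|\zeta|\ge1$.

Fix letters $i\ne j$. The functions $\mathcal N\varphi_{i^n}-\mathcal N\varphi_{j^n}$ converge near $\overline\Omega$, and the limit is nonzero by (D). Choose a word $v$ such that $\varphi_v(\overline\Omega)$ avoids its zeros, and consider the words $i^nv$ and $j^nv$. For every large $k$ we obtain $w_1,w_2\in I^k$ with
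$$|\mathcal N\varphi_{w_1}-\mathcal N\varphi_{w_2}|\asymp1\quad\text{on }\overline\Omega,\tag{2.2}$$
with constants independent of $k$.

Let $M\ge1$ bound all $|\mathcal N\varphi_w|$ on $\overline\Omega$. Call a pair $(f,U)$ *admissible* if $U>0$, $|f|\le U$ and $|\nabla f|,|\nabla U|\le4M|\zeta|U$. For $w\in I^k$ put $g_w=e_\zeta(\varphi_w')f\circ\varphi_w$ and $U_w=U\circ\varphi_w$. Set
$$f_1=\sum p_wg_w=\mathcal L_\zeta^kf,\qquad U_1^2=\sum p_wU_w^2,\qquad U_2^2=\tfrac12(U_1^2+|f_1|^2).$$
If $\tau^k\le1/4$, then $|\nabla f_1|,|\nabla U_1|\le2M|\zeta|U_1$. Since $|f_1|\le U_2\le U_1\le\sqrt2U_2$, the pair $(f_1,U_2)$ is admissible.

Call a point *resonant* if $|f_1|^2>(1-\varepsilon)U_1^2$ there. We have
$$U_1^2-|f_1|^2=\sum p_w(U_w^2-|g_w|^2)+\sum p_w|g_w-f_1|^2 .$$
So at a resonant point $g_w=(1+o(1))f_1$ and $U_w=(1+o(1))|g_w|$ for every $w$. Here $o(1)\to0$ as $\varepsilon\to0$ with $k$ fixed.

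Let $y,y'$ be resonant points of one cylinder $\varphi_vK$, where $v\in W(\eta/|\zeta|)$ and $\eta$ is small. Admissibility gives $f(\varphi_wy')/f(\varphi_wy)=1+O(\tau^k\eta)$. Hence the phase $\Theta=\operatorname{Re}(\zeta\log(\varphi_{w_1}'/\varphi_{w_2}'))$ satisfies
$$e^{i(\Theta(y')-\Theta(y))}=1+O(\tau^k\eta)+o(1).$$
On the other hand, for all $y'$ in the cylinder,
$$\Theta(y')-\Theta(y)=\operatorname{Re}\big(\zeta\,(\mathcal N\varphi_{w_1}-\mathcal N\varphi_{w_2})(y)\,(y'-y)\big)+O(\eta^2).$$
By (2.2) and Lemma 2.1(b), this has modulus between $c\eta$ and $C\eta$ on a set of $\varphi_v\mu$-measure at least $c$.

Choose $\eta$ small, then $k$ large, then $\varepsilon$ small. We conclude that the non-resonant points have $\varphi_v\mu$-measure at least $c$, for every such $v$. As $U_1$ varies by a bounded factor on each cylinder,
$$\int U_2^2\,d\mu\le(1-c)\int U_1^2\,d\mu=(1-c)\int U^2\,d\mu .$$

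Iterate, starting from $(e_\zeta(\varphi_u'),1)$. Since $\mathcal L_\zeta$ is a contraction of $L^2(\mu)$, the function $F_\zeta=\sum_{w\in I^n}p_we_\zeta(\varphi_{uw}')$ has $L^2(\mu)$-norm at most $Ce^{-cn}$. It is $M|\zeta|$-Lipschitz, so Lemma 2.1(a) gives $\sup_K|F_\zeta|\le C|\zeta|e^{-cn}$. A Fejér kernel now bounds the probability in the lemma by
$$CR^{-d}\int_{|\zeta|\le R}|F_\zeta(y)|\,d\zeta\le CR^{-d}(1+R^{d+1}e^{-cn}).\qquad∎$$

Fix $L>3$ so large that, for large $R$, every word in $W(R^{3-L})$ has length at least $C_1\log R$. From now on
$$R=r^{-\kappa},\qquad\eta=R^{-L-1},$$
where $\kappa>0$ is a small constant and $r\to0$.

### 2.3. Overlapping cylinders separate at every scale

For $a\in I^n$ and $y\in K$, let $M(a,y)$ be the total weight of the words $a'\in I^n$ satisfying
$$|\varphi_{a'}(y)-\varphi_a(y)|\le r,\qquad|\varphi_{a'}'(y)/\varphi_a'(y)-1|\le\eta.\tag{2.3}$$
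Define $M^+(a,y)$ in the same way, with $(rR,2\eta)$ in place of $(r,\eta)$.

**Lemma 2.3.** *There is $c_0>0$ with the following property. Fix $\beta>0$ and then a sufficiently small $\kappa$. If $n=O(\log(1/r))$, and $a\in I^n$ and $y\sim\mu$ are independent, then for small $r$*
$$\mathbb E\Big[1_{\{\rho_a\ge r^{1-\beta}\}}\frac{M(a,y)-p_a}{M^+(a,y)}\Big]\le R^{-c_0}.$$

*Proof.* Classify the words $a'\ne a$ by the last position $j$ at which they differ from $a$. Write $a=bw$ and $a'=b'w$ with $|b|=|b'|=j$. The point $z=\varphi_w(y)$ has law $\mu$ and is independent of $b$. Condition (2.3) becomes the same condition for $(b',b,z)$.

Let $m(z)$ and $m^+(z)$ be the weights of the words $b'$, with last letter different from that of $b$, that satisfy the two versions of this condition. Then $(M-p_a)/M^+$ is at most the sum over $j$ of $m/m^+$, where $0/0=0$. So we estimate $\int m/m^+\,d\mu$ for a fixed $b$ with $\varepsilon:=r/\rho_b\le r^\beta$.

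Suppose $b'$ is counted by $m$ somewhere on $K$. Then $F=(\varphi_{b'}-\varphi_b)/\rho_b$ belongs to a fixed locally bounded family on $\Omega'$. By (D), this family has no constant limit. By compactness and Hurwitz's theorem, $|F|\asymp|P|$ on $\overline\Omega$ for a monic polynomial $P$ of degree at most $k_0$. The number $k_0$ and the implied constants are uniform.

If $b'$ is counted by $m(z)$, let $t=t(b',z)$ be the least power of two that is at least $\max\{\varepsilon,\operatorname{dist}(z,P^{-1}(0))\}$. Then $r\le t\le C\varepsilon^{1/k_0}$. Put $A=cR^{1/k_0}$ with $c$ small. We claim that
$$b'\text{ is counted by }m^+(z')\text{ for every }z'\in K\cap B(z,At).\tag{2.4}$$
If the distance from $z$ to the zeros is at least $\varepsilon$, then $|P(z')|\le(1+2A)^{k_0}|P(z)|$. Otherwise $|F(z')|\le\varepsilon+CA\varepsilon$. In both cases $|F(z')|\le\varepsilon R$. Moreover, $\varphi_{b'}'/\varphi_b'$ changes by at most $CAt\le C(Rr^\beta)^{1/k_0}\le\eta$. This proves (2.4).

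Write $m=\sum_tm_t$ according to the value of $t$. Take $v\in W(cAt)$, with $c$ so small that $\operatorname{diam}\varphi_vK<At$. Let $\mathcal E$ be the set of words counted by $m_t$ somewhere on $\varphi_vK$. By (2.4), $m^+\ge p(\mathcal E)$ on all of $\varphi_vK$. Each word is counted by $m_t$ only on $k_0$ balls of radius $t$. Lemma 2.1(a) therefore gives
$$\int\frac{m_t}{m^+}\,d\varphi_v\mu\le CA^{-\alpha_0}.$$
Average over $v$, and sum over $t$ and $j$. The total is $O(R^{-\alpha_0/k_0}\log^2(1/r))$, so we may take $c_0=\alpha_0/(2k_0)$. ∎

### 2.4. Convolution structure

For a finite measure $\theta$ put $\operatorname{Col}\theta=(\theta\times\theta)\{|z-z'|\le1/R\}$.

**Proposition 2.4.** *Suppose $\alpha<H/\chi$. There are $\kappa,c_1\in(0,1)$ such that, for every small $r$, one can construct a random point $X\sim\mu$, random data $(1_{\mathcal G},x,t,\theta,\psi)$, where $\mathcal G$ is an event, and random points $B,Y$ with the following properties. Given the data, $B$ and $Y$ are independent with laws $\theta$ and $\mu$. Moreover:*

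1. *On $\mathcal G$,*
$$X=x+rR\,(B+t\psi(Y))+O(r/R),$$
*where $|B|\le C$, $|t|\asymp1$, and $\psi:K\to\mathbb K\cap\Delta_C$ is $C$-bi-Lipschitz.*
2. *$\mathbb E[1_{\mathcal G}\operatorname{Col}\theta]\le R^{-c_1}$.*
3. *Given $\mathcal G$, $\theta$ and $\psi$, the probability that $t$ lies in any prescribed ball of radius $1/R$ is at most $CR^{-d}\log R$.*
4. *$\mathbb P(\mathcal G^c)\to0$. If $\alpha=d$, then $\mathbb P(\mathcal G^c)\le R^{-c_1}$.*

*Proof.* Choose $s_1,s_2$ and $\beta>0$ with $\alpha<s_1<s_2<(1-2\beta)H/\chi$. Put $n=\lfloor(1-2\beta)\log(1/r)/\chi\rfloor$, and let $a\in I^n$ be random. Write $\ell(a)=\lceil-\log\rho_a\rceil$. Outside an event of probability $r^c$,
$$e^{-\ell(a)}\ge r^{1-\beta},\qquad p_a\le r^{s_2}.\tag{2.5}$$
This follows from Hoeffding's inequality. For the first bound, cut $a$ into long blocks of fixed length and use $\rho_{uv}\asymp\rho_u\rho_v$.

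By exact dimensionality, there is a union $\mathcal U$ of at most $r^{-s_1}$ grid cubes of side $rR$ with $\mu(\mathcal U)\to1$. If $\alpha=d$, take all the cubes that meet $K$.

Given $a$, choose a random $v\in W(\varrho)$, where $\varrho=\min\{1/2,\,rR^Le^{\ell(a)}\}$. Take an independent $y_0\sim\mu$ and put $y=\varphi_v(y_0)$. Then $y$ has law $\mu$ and is independent of $a$. Define
$$\mathcal G=\{e^{-\ell(a)}\ge r^{1-\beta},\ \varphi_a(y)\in\mathcal U\}.$$
Property 4 follows, for small $c_1$.

For each $y$, partition $I^n$ into classes according to three quantities: the integer $\ell(a)$, the cube of side $rR$ containing $\varphi_a(y)$, and the cube of side $c\eta e^{-\ell(a)}$ containing $\varphi_a'(y)$. Here $c$ is so small that the second inequality of (2.3) holds within each class.

Let $Q$ be the class of $a$, and draw $a'$ from $p$ conditioned on $Q$. The law of $v$ depends on $a$ only through $\ell(a)$, so $(a',v)$ has the same law as $(a,v)$. Independently choose $w_1\in W(R^{3-L})$, $w_2\in W(R^{-2})$ and $Y\sim\mu$. Then
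$$X=\varphi_{a'vw_1w_2}(Y)$$
has law $\mu$. Set
$$B=\frac{\varphi_{a'}(y)-\varphi_a(y)}{rR},\qquad t=\frac{\varphi_{avw_1}'(\varphi_{w_2}y_*)}{rR^3},$$
$$x=\varphi_{avw_1w_2}(y_*),\qquad\psi=R^2(\varphi_{w_2}-\varphi_{w_2}(y_*)).$$
Let $\theta$ be the law of $B$ given $(a,v,y_0)$.

*Property 1.* On $\mathcal G$ we have $\varrho\le r^\beta R^L\le\eta$, if $\kappa$ is small. By Taylor's formula at $y$, the function $\varphi_{a'}-\varphi_a$ equals $rRB$ on $\varphi_vK$ up to an error
$$O\big(e^{-\ell(a)}(\eta\varrho+\varrho^2)\big)=O(r/R).$$
Linearizing $\varphi_{avw_1}$ on $\varphi_{w_2}K$ adds an error $O(rR^3\cdot R^{-4})$.

*Property 3.* Condition on $(a,v,y_0,w_2)$ and apply Lemma 2.2 to each of the $O(\log R)$ possible lengths of $w_1$.

*Property 2.* For fixed $y$, the event $\mathcal G$ is a union of classes. Averaging $a$ over its class gives
$$\mathbb E[1_{\mathcal G}\operatorname{Col}\theta]\le\mathbb E\big[1_{\mathcal G}\min\{1,M(a,y)/p(Q)\}\big].$$
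The words counted by $M^+(a,y)$ lie in boundedly many classes neighbouring $Q$, and each class neighbours boundedly many others. Thus $\mathbb E[M^+/p(Q)]\le C$. So $M^+\le R^{c_0/2}p(Q)$ outside an event of probability $CR^{-c_0/2}$.

For each $y$, there are at most $Cn\eta^{-2}r^{-s_1}$ classes in $\mathcal G$. Hence, for small $\kappa$,
$$\mathbb P(\mathcal G,\ p(Q)<Rr^{s_2})\le Cn\eta^{-2}Rr^{s_2-s_1}\le1/R.$$
On $\mathcal G$, outside these two events and the failure of (2.5), we have
$$\frac{M}{p(Q)}\le\frac1R+R^{c_0/2}\,\frac{M-p_a}{M^+}.$$
Lemma 2.3 completes the proof. ∎

### 2.5. Conclusion

If $\alpha=H/\chi$ there is nothing to prove, so assume $\alpha<H/\chi$. Fix a small $\varepsilon>0$, to be chosen after $\kappa$ and $c_1$. Obtain $\mu_0$ from $\mu$ by deleting the heavy cubes of Lemma 2.1(c) of side at most $R^{-1/3}$. Its mass is at least $1-R^{-c_\varepsilon/3}$. Put $\nu=\psi\mu_0$ and $\sigma=\theta*(t\nu)$, where $t\nu$ is the dilate of $\nu$ by $t$.

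We use the standard comparison, valid for positive measures $\omega$,
$$\int_{|\xi|\le T}|\hat\omega|^2\asymp T^d\,(\omega\times\omega)\{|z-z'|\le1/T\}.\tag{2.6}$$
On $\mathcal G$, for $T\ge R^{1/2}$, it gives
$$\int_{|\xi|\le CT}\ \sup_{|\xi'-\xi|\le1}|\hat\nu(\xi')|^2\,d\xi\le CT^{d-\alpha+\varepsilon}.\tag{2.7}$$
The supremum may be inserted by Sobolev's inequality, because the derivatives of $\hat\nu$ of order at most two are Fourier transforms of complex measures dominated by $C\nu$.

Let $R^{1/2}\le|\xi|\le2R$. By property 3, $\bar t\xi$ lies in any given unit ball with conditional probability at most $C|\xi|^{-d}\log R$. By (2.7), the conditional expectation of $|\hat\nu(\bar t\xi)|^2$ is at most $C|\xi|^{\varepsilon-\alpha}\log R$. Now $\hat\sigma(\xi)=\hat\theta(\xi)\hat\nu(\bar t\xi)$. So (2.6) and property 2 give, for $R^{1/2}\le T\le R$,
$$\mathbb E\Big[1_{\mathcal G}\int_{T\le|\xi|\le2R}|\hat\sigma|^2\Big]\le CR^{d-c_1}T^{\varepsilon-\alpha}\log R.\tag{2.8}$$

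**Dimension.** Suppose $\alpha<d$. Take $T=R^{1-c_1/4}$. Use (2.7) for $|\xi|\le T$ and (2.8) for $|\xi|\ge T$. If $\varepsilon$ is small enough, (2.6) yields
$$\mathbb E[1_{\mathcal G}\operatorname{Col}\sigma]\le R^{-\alpha-2c_2}$$
for some $c_2>0$. So, with probability $1-o(1)$, the event $\mathcal G$ holds and $\operatorname{Col}\sigma\le R^{-\alpha-c_2}$.

Shannon entropy is at least minus the logarithm of the collision probability, and $\sigma$ has mass $1-o(1)$. On this event, the law of $X$ given the data therefore has entropy at least $(\alpha+c_2-o(1))\log R$ at scale $r$. Its entropy at scale $rR$ is $O(1)$. Concavity of conditional entropy gives
$$H(\mu;r)-H(\mu;rR)\ge(\alpha+c_2-o(1))\log R.$$
Since $\log R=\kappa\log(1/r)$, this contradicts (2.1). Thus $\alpha=d$.

**Absolute continuity.** Choose a Schwartz function $k$ with $\hat k=1$ on $|\xi|\le1$ and $\hat k=0$ on $|\xi|\ge2$. Put $k_r=r^{-d}k(\cdot/r)$ and $q_r=k_r-k_{2r}$. Translating $q_r$ by $O(r/R)$ changes it by $O(1/R)$ in $L^1$. So properties 1 and 4 give
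$$\|\mu*q_r\|_1\le CR^{-c}+\mathbb E\big[1_{\mathcal G}\|\sigma*q_{1/R}\|_1\big].$$
Since $\sigma$ has bounded support, $\|\sigma*q_{1/R}\|_1\le C\|\sigma*q_{1/R}\|_2+C/R$. Apply Plancherel's theorem and (2.8) with $T=R/2$, $\alpha=d$ and $\varepsilon=c_1/2$. We obtain $\|\mu*q_r\|_1\le Cr^c$. Hence the series
$$\mu=\mu*k_1+\sum_{j\ge1}\mu*q_{2^{-j}}$$
converges in $L^1$. This proves Theorem C. ∎

## 3. Expanding systems

From now on $S$ is as in Theorem A. We use two basic facts [SW, AJSW]. The set $J_i$ is the Julia set of the semigroup $H_i^i$. Also, $J_i=\bigcup g^{-1}(J_j)$, where the union is over all generators $g$ on all edges $i\to j$.

By (1.1), there is $r_0>0$ such that, for $x\in J_j$, all inverse branches of all $g\in H_i^j$ are defined and univalent on $B(x,r_0)$. Indeed, choose $N$ and $r_0$ so that the branches of words of length $N$ contract these discs by $1/2$, and compose. The branches have bounded distortion on $B(x,r_0/2)$. Note that *an inverse branch determines its rational map*.

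The preimages in $J_j$ of any point of any $J_{j'}$, under $H_j^{j'}$, form an infinite set that is backward invariant under $H_j^j$. By Montel's theorem this set is dense in $J_j$.

**The exponent.** Let $N_{ij}(x,T)$ count the inverse branches at $x$ of maps in $H_i^j$ whose derivative has norm at least $1/T$. The exponent of convergence is $\limsup_{T\to\infty}\log N_{ij}(x,T)/\log T$.

Given $i',j'$ and $x'\in J_{j'}$, precompose these branches with one fixed branch taking $x'$ into $B(x,r_0/2)$. Postcompose each with a branch of one fixed map in $H_{i'}^i$. This operation is injective, so $N_{ij}(x,T)\le N_{i'j'}(x',CT)$. Thus $s=s(S)$ is independent of all choices. It is positive because some generator has degree at least two.

**The upper bound.** Every $y\in J_i$ has a forward orbit that stays in the sets $J_j$. Stop when the derivative first exceeds $1/r$. The endpoint is within $r_0/2$ of one of finitely many fixed base points $x\in J_j$. So $y$ is within $Cr$ of a preimage counted by $N_{ij}(x,C/r)$. Therefore
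$$\overline{\dim}_BJ_i\le s.\tag{3.1}$$

Fix a vertex $i$ and write $G=H_i^i$ and $J=J_i$. For a map $f$ of degree at least two, let $E(f)$ be its exceptional set.

**Lemma 3.1.** *There is $f\in G$ of degree at least two such that either $E(f)=\emptyset$, or, in a suitable coordinate, $E(f)=\{\infty\}$ and $G$ consists of polynomials.*

*Proof.* Choose $f$ with $E=E(f)$ as small as possible. A point at which $f^3$ is totally ramified belongs to $E$. This holds because $f$ has at most two totally ramified points and is injective on them.

Exceptional points are totally ramified, so $E(g\circ f^3)\subset E$ for every $g\in G$. Minimality gives equality, and hence $g^{-1}E=E$.

Suppose $\#E=2$. For $a\in H_i^j$ and $b\in H_j^i$ we have $a^{-1}b^{-1}E=E$. So $E_j:=b^{-1}E=a(E)$ is a two-point set independent of $a$ and $b$. Every generator $g$ on an edge $j\to k$ satisfies $g^{-1}E_k=E_j$. Sending each $E_j$ to $\{0,\infty\}$ makes $S$ monomial, a contradiction. ∎

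Fix such an $f$. It is hyperbolic by (1.1). After passing to an iterate, it has a repelling fixed point $q$, with multiplier $\lambda$. The closure $P$ of its postcritical set is countable and disjoint from $J$. The postcritical set has at least three points, since $f$ is not conjugate to a power map.

Let $\Psi:\mathbb C\to\widehat{\mathbb C}$ be the Poincaré function:
$$\Psi(0)=q,\qquad\Psi(\lambda z)=f(\Psi(z)).$$
Scale it so that it maps $\Delta_2$ univalently into $B(q,r_0/2)$.

The image of $\Psi$ is $\widehat{\mathbb C}\setminus E(f)$. By the functional equation, every non-exceptional postcritical point is a critical value of $\Psi$. Also, $\Psi$ is a covering over $\widehat{\mathbb C}\setminus P$. To see this, take a disc that avoids $P$ and contains $\Psi(z)$. The branches of $f^{-n}$ taking $\Psi(z)$ to $\Psi(z/\lambda^n)$ form a normal family on it and converge to $q$. Then $\lambda^n\Psi^{-1}\circ f^{-n}$ gives the required inverse branch.

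Put $J^*=\Psi^{-1}(J)\cap\Delta_1$.

**Lemma 3.2.** *The following are equivalent: (i) $J$ lies in a circle; (ii) near $q$, $J$ lies in an analytic arc; (iii) $J^*$ lies in a line.*

*Proof.* Clearly (i) implies (ii). Since $\lambda^{-n}J^*\subset J^*$ for all $n$, (ii) implies (iii).

Assume (iii). A rational Julia set with a nonempty relatively open part contained in a smooth curve lies in a circle [EvS, BE]. So $J(f)$ lies in a circle, and $f$ maps this circle into itself. The circle agrees with our arc near $q$, because $J(f)$ is perfect. Finally, $J\subset f^n(J\cap U)$ for any neighbourhood $U$ of $q$ and large $n$. This gives (i). ∎

Each $J_j$ is mapped into $J_i$ by a map that is locally univalent along $J_j$. So criterion (ii) shows that $d(S)$ is independent of the vertex.

## 4. Rigidity

Let $\mu_f$ be the measure of maximal entropy of $f$. The normalized counting measures on $f^{-n}(x)$ converge to $\mu_f$, uniformly for $x$ in compact sets disjoint from $E(f)$ [Ly]. In particular, the convergence is uniform on $J$.

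The first lemma is a special case of Levin's results [Le]. We include a proof.

**Lemma 4.1.** *There is no holomorphic chart at a point of $J(f)$ in which $\mu_f$ is locally invariant under real translations.*

*Proof.* Suppose there is one. Take a repelling periodic point in the chart, and replace $f$ by an iterate fixing it. Let $\Theta$ be its Poincaré function and $\lambda_1$ its multiplier. The function $\Theta$ is locally univalent over $J(f)$.

The measure $M=\Theta^*\mu_f$ is invariant, up to a constant factor, under multiplication by $\lambda_1$. Near $0$ it is invariant under the flow of a nonvanishing holomorphic vector field. Rescale by $\lambda_1^n$ and pass to a subsequence. We find that $M$ is invariant under a one-parameter group of translations, which we may take to be $\mathbb R$. Thus $\Sigma=\Theta^{-1}(J(f))$ is a union of horizontal lines. It has empty interior.

Let $\gamma$ be a conformal germ at a point of $\Sigma$ with $\Theta\circ\gamma=\Theta$. It preserves $M$. It maps a horizontal segment of $\Sigma$ to a horizontal segment, since otherwise $\Sigma$ would have interior. So $\gamma'$ is real on that segment.

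It is also constant there. Equal small squares centred at two points of the segment have equal positive mass. If $|\gamma'|$ differed at their centres, horizontal invariance would give their images different masses.

Hence $\gamma$ is affine. Since $\Theta$ is nonconstant, $\gamma(z)=\pm z+b$. These maps form a discrete group $\Gamma$, which is transitive on the infinite fibres of $\Theta$ over $J(f)$. Its translation subgroup is nonzero and is mapped into itself by $\lambda_1$. It cannot have rank two, since then $\Sigma$ would be dense.

So the translation subgroup is $\omega\mathbb Z$, the multiplier $\lambda_1$ is an integer, and $\Theta(z)=F(e^{2\pi iz/\omega})$. The function $F$ takes each value in $J(f)$ at most twice, so it is rational by Picard's theorem. It satisfies $f(F(w))=F(w^{\lambda_1})$. Thus $F^{-1}(J(f))$ is the unit circle.

If $\Gamma$ contained a non-translation, we would have $F(w)=F(b/w)$ for some $b$ with $|b|=1$. Then $\sqrt b$ would be a critical point of $F$ over $J(f)$, which is impossible. So $\deg F=1$ and $f$ is conjugate to a power map. This contradicts $\#E(f)\le1$. ∎

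Call a sequence $(A_n)$ *marked* if, for some constant $C_*$,
$$A_n=a_n\circ f^{m_n},\qquad a_n\in G,\qquad m_n\to\infty,\qquad\sup_{\widehat{\mathbb C}}\|A_n'\|\le e^{C_*m_n}.$$

**Lemma 4.2.** *Let $(A_n)$ be marked. Suppose that holomorphic maps $k_n$ converge uniformly to the identity on a disc centred at a point of $J(f)$, and that $A_n\circ k_n=A_n$. Then $k_n=\mathrm{id}$ for large $n$.*

*Proof.* Take a coordinate in which the disc is $\Delta_4$ and $0\in J(f)$. Suppose that $D_n=k_n-\mathrm{id}\not\equiv0$ along a subsequence.

By equidistribution, $A_n^{-1}(q)$ meets $\Delta_1$ for large $n$. Around such a point, $A_n$ is injective on a disc of radius $ce^{-C_*m_n}$, because it maps this disc into $B(q,r_0)$. Hence $|D_n|\ge ce^{-C_*m_n}$ at that point; otherwise $k_n$ would be the identity near it.

Also $|D_n|\le1$ on $\Delta_4$. By the Poisson–Jensen formula, the set $Z_n$ of zeros of $D_n$ in $\Delta_3$ has $O(m_n)$ elements, and
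$$|D_n'/D_n|(z)\le Cm_n\big(1+\operatorname{dist}(z,Z_n)^{-1}\big)\quad\text{on }\Delta_2.$$
The set $J(f)\cap\Delta_1$ has positive Hausdorff dimension. So it contains a point $z_n$ at distance at least $m_n^{-C}$ from $Z_n$. For a suitable constant $C'$, it follows that $D_n/D_n(z_n)\to1$ uniformly on $B(z_n,m_n^{-C'})$.

The same holds on $B(z_n,|D_n(z_n)|\varepsilon_n^{-1/2})$, where $\varepsilon_n=\sup_{\Delta_3}(|D_n|+|D_n'|)\to0$. Let $\sigma_n$ be the larger of the two radii. Then
$$\sigma_n\to0,\qquad\sigma_n\ge m_n^{-C'},\qquad t_n:=D_n(z_n)/\sigma_n\to0.$$

In the coordinate $w=(z-z_n)/\sigma_n$, the map $k_n$ is injective and has the form $w\mapsto w+(1+o(1))t_n$ on $\Delta_1$. After passing to a subsequence and rotating, $t_n/|t_n|\to1$. Suitable positive or negative iterates of $k_n$ then converge on $\Delta_{1/2}$ to any prescribed small real translation. These iterates preserve $A_n^{-1}(q)$.

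By hyperbolicity and Koebe's theorem, there are $j_n=O(\log m_n)$ such that the maps $w\mapsto f^{j_n}(z_n+\sigma_nw)$ are univalent on $\Delta_1$ and converge, along a subsequence, to a univalent map $\Lambda$ with $\Lambda(0)\in J(f)$. Locally they identify $A_n^{-1}(q)$ with $f^{-(m_n-j_n)}(a_n^{-1}(q))$.

Since $a_n^{-1}(q)\subset J$ and $m_n-j_n\to\infty$, the normalized counting measures on the latter sets converge to $\mu_f$. So $\Lambda^*\mu_f$ is locally invariant under real translations. This contradicts Lemma 4.1. ∎

**Proposition 4.3.** *Let $(A_n)$ be marked and let $B_n\in G$. Let $h_n$ be holomorphic on discs exhausting $\mathbb C$, with $h_n\to\mathrm{id}$ locally uniformly. If*
$$A_n\circ\Psi=B_n\circ\Psi\circ h_n,$$
*then $h_n=\mathrm{id}$ for large $n$.*

*Proof.* **Step 1: $h_n$ descends through $\Psi$.** Consider the analytic curve $Z=\{(z,z'):\Psi(z)=\Psi(z')\}$. Near a point lying over $J(f)$, it is the graph of a germ $\gamma$ with $\Psi\gamma=\Psi$. The maps $k_n=h_n^{-1}\gamma^{-1}h_n\gamma$ tend to the identity, and
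$$A_n\Psi k_n=B_n\Psi\gamma^{-1}h_n\gamma=B_n\Psi h_n\gamma=A_n\Psi\gamma=A_n\Psi.$$
By Lemma 4.2, $k_n=\mathrm{id}$ for large $n$. So, on this piece of $Z$,
$$\Psi(h_n(z))=\Psi(h_n(z')).\tag{4.1}$$

Every local irreducible branch of $Z$ contains a point over the connected set $\widehat{\mathbb C}\setminus P$. By path lifting, this point can be joined, in the part of $Z$ over $\widehat{\mathbb C}\setminus P$, to a point over $J(f)$. By analytic continuation, (4.1) holds on the branch for large $n$.

Finitely many branches cover any compact part of $Z$. So for each $\rho$ and all large $n$, there is a holomorphic map $M_n$ on $\Psi(\Delta_\rho)$ with
$$M_n\circ\Psi=\Psi\circ h_n,\qquad A_n=B_n\circ M_n,$$
and $M_n\to\mathrm{id}$ uniformly there.

**Step 2: $M_n$ is Möbius.** If $E(f)=\emptyset$, choose $\rho$ with $\Psi(\Delta_\rho)=\widehat{\mathbb C}$. Then $M_n$ is a rational map close to the identity, so it has degree one.

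Otherwise $G$ consists of polynomials, $J$ is bounded, and $M_n$ is defined on any prescribed disc for large $n$. For $g\in G$ of degree $D$, put
$$\beta_g(z)=z\prod_{g(y)=q}(1-y/z)^{1/D}.$$
All the points $y$ lie in $J$, so $\beta_g(z)=z+O(1)$ near infinity, uniformly in $g$. Fix $R_1$ such that, on $\{|z|>R_1\}$, every $\beta_g$ is univalent, satisfies $|\beta_g(z)/z-1|<1/10$, and has image containing $\{|w|>2R_1\}$.

On the annulus $4R_1<|z|<5R_1$, the function $(\beta_{B_n}\circ M_n)^{\deg B_n}$ is a constant multiple of $\beta_{A_n}^{\deg A_n}$. Winding numbers show that the two degrees agree. Thus $\beta_{B_n}\circ M_n=b_n\beta_{A_n}$ for a constant $b_n$, and $|b_n|>0.8$ for large $n$. The formula $M_n=\beta_{B_n}^{-1}(b_n\beta_{A_n})$ extends $M_n$ to $\{|z|>4R_1\}$, with a simple pole at infinity. So $M_n$ is affine.

**Step 3: $M_n$ is the identity.** Let $z$ be a critical point of $\Psi$. The relation $M_n\Psi=\Psi h_n$ shows that $h_n(z)$ is also critical for large $n$. Critical points are isolated, so $h_n(z)=z$ for large $n$. Hence $M_n$ eventually fixes any given critical value of $\Psi$. In the polynomial case it also fixes $\infty$. It therefore fixes three postcritical points of $f$. So $M_n=\mathrm{id}$, and $h_n=\mathrm{id}$ because $\Psi$ is injective near $0$. ∎

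## 5. Proofs of Theorem A and Corollary B

Write $d=d(S)$. Let $\mathcal B$ be the semigroup of univalent maps $\varphi:\Delta_1\to\Delta_1$ such that $g\circ\Psi\circ\varphi=\Psi$ for some $g\in G$. It contains $z/\lambda$ and preserves $J^*$. If $d=1$, rotate the coordinate so that $J^*\subset\mathbb R$. By the identity theorem, all maps in $\mathcal B$ are then real.

### Many branches with nearly equal derivatives

Some iterate $f^\ell$ maps $\Psi(\Delta_{1/2})$ over $J$. So all but finitely many inverse branches at $q$ of elements of $G$ give elements of $\mathcal B$ after postcomposition with a branch of $f^{-\ell}$. Different branches give different elements, and derivatives change by a bounded factor.

Fix $0<s'<s$. It follows that, for a sequence $T\to\infty$, at least $T^{s'}$ elements $\varphi\in\mathcal B$ satisfy $1/T\le|\varphi'(0)|\le2/T$.

By Lemma 3.2, $J^*$ contains $d+1$ affinely independent points. Surround them by disjoint closed discs $D_0,\dots,D_d$. If $d=2$, take the discs so small that no line meets all three. Backward orbits are dense, so there are $\gamma_j\in\mathcal B$, univalent on $\Delta_2$, with $\gamma_j(\Delta_1)\subset D_j$.

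Fix $\varepsilon>0$ and put $m=\lceil\varepsilon\log T\rceil$. Apply the pigeonhole principle to the derivatives of the maps $\gamma_j\circ\varphi$. We obtain families $\mathcal C_0,\dots,\mathcal C_d\subset\mathcal B$ with these properties:

- each $\mathcal C_j$ has at least $cT^{s'}/m^2$ elements;
- each $\varphi\in\mathcal C_j$ maps into $D_j$ and has $|\varphi'(0)|\asymp1/T$;
- within each $\mathcal C_j$, the ratios of the derivatives at $0$ are $1+O(1/m)$.

For $\varphi\in\bigcup\mathcal C_j$ put
$$\hat\varphi(z)=\lambda^{-m}\varphi(\lambda^{-m}z).$$
This map is univalent on $\Delta_{|\lambda|^m}$. If $\varphi$ is a branch of $g\in G$, then
$$A_\varphi\circ\Psi\circ\hat\varphi=\Psi,\qquad\text{where }A_\varphi=f^m\circ g\circ f^m.$$
By (1.1), $g$ is defined by a word of length $O(\log T)=O(m)$. So every sequence of maps $A_\varphi$ with $T\to\infty$ is marked.

### Selecting a dually separated system

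Say that $\varphi_1$ and $\varphi_2$ are *linked* if $\psi_1\circ\hat\varphi_1=\psi_2\circ\hat\varphi_2$ for some univalent maps $\psi_1,\psi_2:\Delta_{|\lambda|^m}\to\mathbb C$.

By Koebe's theorem, such maps, once normalized by $\psi(0)=0$ and $\psi'(0)=1$, tend to the identity locally uniformly as $m\to\infty$. So for a linked pair we have $\hat\varphi_2=h\circ\hat\varphi_1$, where $h=\psi_2^{-1}\circ\psi_1$ satisfies
$$h(z)=\frac{\varphi_2'(0)}{\varphi_1'(0)}\,z+o(1)\tag{5.1}$$
locally uniformly, on discs exhausting $\mathbb C$.

**Claim.** *For large $T$, no member of $\bigcup\mathcal C_j$ is linked to two different members of the same $\mathcal C_j$.*

Suppose that, along a sequence of $T$, some $\varphi_0$ is linked to $\varphi_1\neq\varphi_2$ in the same family. Compose one of the two maps (5.1) with the inverse of the other. We get $\hat\varphi_2=h\circ\hat\varphi_1$ with $h\to\mathrm{id}$. Then $A_{\varphi_1}\Psi=A_{\varphi_2}\Psi h$ on the image of $\hat\varphi_1$, and hence on the whole disc where $h$ is defined. Proposition 4.3 gives $h=\mathrm{id}$, a contradiction. This proves the claim.

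Every map is linked to itself, so distinct members of one $\mathcal C_j$ are not linked. By the claim, we can choose one member from each of $\mathcal C_1,\dots,\mathcal C_d$ so that the chosen members are not linked to each other. Add all of $\mathcal C_0$, except the at most $d$ members linked to those chosen. Let $\Phi=\{\phi_i\}$ consist of the corresponding maps $\hat\varphi$. For large $T$ it is an IFS on $\Omega=\Delta_1$, and its attractor $K$ lies in $J^*$.

*$\Phi$ satisfies (D).* Otherwise there are letters $i\neq j$ and words $u_k,v_k$ with $\mathcal N\phi_{u_ki}-\mathcal N\phi_{v_kj}\to0$. Along a subsequence, the normalizations of $\phi_{u_k}$ and $\phi_{v_k}$ converge to univalent maps $\psi_1,\psi_2$ on $\Delta_{|\lambda|^m}$. Then $\mathcal N(\psi_1\circ\phi_i)=\mathcal N(\psi_2\circ\phi_j)$, so these two compositions differ by an affine map. Thus the maps indexed by $i$ and $j$ are linked, which is false.

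*$\Phi$ satisfies (N).* The set $\lambda^mK$ meets every $D_j$, which settles the case $d=1$. If $\psi$ is normalized and univalent on $\Delta_1$, then $\lambda^m\psi(z)=\lambda^mz+O(|\lambda|^{-m})$ on $K$, uniformly in $\psi$. So for $d=2$ and large $T$, the set $\psi(K)$ is not collinear.

### Proof of Theorem A

Give $\Phi$ equal weights. Then
$$H\ge(s'-o(1))\log T,\qquad\chi\le(1+2\varepsilon\log|\lambda|+o(1))\log T.$$
Taking $s'$ near $s$, $\varepsilon$ small and $T$ large, we can make $H/\chi$ exceed any given number below $s$. Since $\Psi(K)\subset J$, Theorem C gives $\dim_HJ\ge\min\{d,s\}$. Together with (3.1), this is the dimension formula.

If $s>d$, we can arrange that $H/\chi>d$. Then $K$ carries an absolutely continuous probability measure, so $\mathcal H^d(J)>0$. The vertex was arbitrary, and $J(S)$ is the finite union of the sets $J_i$. ∎

### Proof of Corollary B

By the Ruelle–Perron–Frobenius theorem [AJSW, §2.3], the transfer operator of the skew product with weight $\|g'\|^{-t}$ has a positive continuous eigenfunction. Its eigenvalue is $e^{\mathcal P(t)}$, where $\mathcal P$ is the pressure. So $\delta$ is the exponent of convergence of the series in which words are counted instead of maps. If there is no exact overlap, this gives $s=\delta$.

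Suppose there is an exact overlap. Order words by length and then lexicographically, and let $w$ be the larger word in the overlap. The least word representing a given element of $H_i^j$ does not contain $w$.

Normalize the transfer operator at $t=\delta$ by its eigenfunction. This makes the weights $\|g'(y)\|^{-\delta}$ comparable to the path probabilities of a Markov chain of backward orbits, whose allowed transitions have probabilities bounded below. By irreducibility, the chain avoids $w$ for $n$ steps with probability at most $Ce^{-cn}$. Since $\|g'\|\le C^n$ for words of length $n$, the series over distinct maps converges for some $t<\delta$. ∎

### The quadratic example

Distinct maps $z^2+c_j$ generate a free semigroup. Indeed, in a composition of length $n$ the coefficient of $z^{2^n-2}$ is $2^{n-1}c_j$, where $z^2+c_j$ is the map applied first. That map can then be cancelled.

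Take three such maps with $c=\max|c_j|<1/4$. The Julia set lies in the annulus
$$1+\sqrt{1-4c}\le|2z|\le1+\sqrt{1+4c},$$
because both complementary discs are forward invariant. So the semigroup is expanding, and
$$s=\delta\ge\frac{\log6}{\log(1+\sqrt2)}>2.$$
Some $c_j$ is nonzero, and the Julia set of that generator is a Jordan curve that is not a circle. So the semigroup is not monomial and $d=2$. Theorem A gives positive area.
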